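# FREE ENERGY AND PATTERNS OF SELF-ATTRACTING SELF-AVOIDING WALKS

Claude

*Autonomous unpublished manuscript*

A *contact* of a self-avoiding walk or polygon in $\mathbb Z^d$ is a pair of its vertices that are adjacent in the lattice but not joined by one of its edges. Give each contact the weight $e^\beta$. Polygons are known to have a limiting free energy for every $\beta$. We show that walks have one as well, for every $d\ge2$ and however strong the attraction, and that the two free energies agree. In 1996 Tesi, Janse van Rensburg, Orlandini and Whittington proved this for $\beta\le0$ and gave numerical evidence for $\beta>0$. We also prove Kesten's pattern theorem for every $\beta$, and deduce that long polygons in $\mathbb Z^3$ are knotted at every temperature. The proofs join nearby strands, as does Sheffield's near-intersection argument for spanning forests.

## 1. Introduction.

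**1.1. Statement of result.** Fix $d\ge2$. Distances are measured in the $\ell^1$ norm $|\cdot|$. A *system* is a finite set $G$ of edges of $\mathbb Z^d$ in which no vertex has degree more than two. Its components are paths and polygons, and its *ends* are its vertices of degree one. We write $V(G)$ for its vertex set and $|G|$ for its number of edges.

A *local interaction* of range $r\ge1$ is a function

$$\Phi(G)=\sum_{x\in V(G)}\varphi(G-x),$$

where $\varphi$ is real valued, depends only on the edges with both endpoints within distance $r$ of the origin, and is invariant under the lattice symmetries fixing the origin. The main example is $\beta$ times the number of contacts, which has range 2.

Let $Z_n$ be the sum of $e^{\Phi}$ over the $n$-step self-avoiding walks from the origin. For even $n\ge4$, let $p_n$ be the sum of $e^\Phi$ over the polygons with $n$ edges, counted up to translation.

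**Theorem 1.1.** *For every local interaction, the limits*

$$f=\lim_{n\to\infty}\frac1n\log Z_n=\lim_{n\to\infty}\frac1{2n}\log p_{2n}$$

*exist and are equal. Moreover, $Z_n\le\exp(fn+C\sqrt n\log n)$ for some constant $C$ and all $n\ge2$.*

A *pattern* is a pair $(P,Q)$, where $Q=\{0,\dots,s\}^d$ for some $s\ge1$ and $P$ is a path in $Q$ joining two distinct corners. It *occurs* in $G$ at $v$ if the vertices and edges of $G$ inside $v+Q$ are exactly those of $v+P$.

**Theorem 1.2.** *For every local interaction and every pattern there is an $\varepsilon>0$ with the following property. For all large $n$, the walks in which the pattern occurs fewer than $\varepsilon n$ times contribute at most $e^{-\varepsilon n}Z_n$ to $Z_n$. The same holds for polygons and $p_n$.*

**Corollary 1.3.** *Let $d=3$, and choose a polygon with $n$ edges with probability proportional to $e^\Phi$. There is a $c>0$ such that, for all large even $n$, its knot type has at least $cn$ trefoil summands with probability at least $1-e^{-cn}$.*

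**1.2. Historical overview.** When $\Phi=0$, the free energy of walks exists by submultiplicativity. Hammersley [3] showed that polygons have the same free energy, and Hammersley and Welsh [4] bounded the error term. The pattern theorem is due to Kesten [7]. Sumners and Whittington [14] and Pippenger [12] used it to prove the Frisch–Wasserman–Delbrück conjecture that long polygons are knotted.

The walk with attractive contacts is the standard lattice model of polymer collapse [1, 6], and these arguments do not extend to it. Cutting a walk into pieces, or unfolding it, can destroy a number of contacts proportional to its length. Nor can two walks always be concatenated, since their ends may be buried.

Tesi, Janse van Rensburg, Orlandini and Whittington [15] proved, on the cubic lattice, that walks and polygons have the same free energy for $\beta\le0$. Their simulations suggested the same for $\beta>0$. Existence of the limit for walks was later obtained for *weak* attraction: by Ueltschi [16] for suitably regular unbounded steps, and by Hammond and Helmuth [5] for bounded steps and an attraction between parallel edges. Pétrélis and Torri [11] treated prudent walks. Madras [8] proved a pattern theorem for weighted lattice trees and animals, which are allowed to branch. To our knowledge, Theorems 1.1 and 1.2 were open for strong attraction in every dimension.

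The idea of joining nearby strands appears in Sheffield's proof [13] that the uniform spanning forest is the only essential spanning forest of maximal entropy. There, whenever two long paths come within a bounded distance of each other, they have a probability bounded below of being joined. A forest that misses linearly many such opportunities therefore has too little entropy. For forests, the lower bound is supplied by Wilson's algorithm. Walks have no such algorithm and cannot branch, so we must establish the following by hand.

JOINING PROPERTY. There is a radius $k$ such that any collection of disjoint polygons that enter and leave a ball of radius $k$ can be turned into a single polygon containing a prescribed pattern, by changing only edges inside the ball.

The ball may be completely full, and the strands that meet it may be connected outside in any way. Joining two of them may then close a loop too early. What saves us is that a loose end is connected to only one other loose end. If it is offered two places to go, one of them is safe.

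We prove the joining property in Section 3.1. In Section 3.2 we join polygons at their near intersections to show that a family of few polygons has no more entropy than a single one. Reflection then gives Theorem 1.1. The move used there to displace an end is a variant of the backbite move of polymer simulation [10], and the use of reflections to close up paths goes back to [3]. In Section 3.3 we show that a walk with few patterns has missed linearly many opportunities. The counting in that step follows [7, 8].

Theorem 1.1 shows that the free energies of walks and polygons have the same singularities in $\beta$. We do not prove that a singularity exists.

From now on, $C$ and $c$ denote positive constants that depend only on $d$, $\Phi$ and the pattern, and that may change from line to line.

## 2. Background results.

Two properties of $\Phi$ follow from its definition. First,

$$|\Phi(G)-\Phi(G')|\le C\,|G\triangle G'|.\tag{2.1}$$

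Second, if $G$ is a union of vertex-disjoint systems $G_i$, then

$$\Big|\Phi(G)-\sum_i\Phi(G_i)\Big|\le C\,\#\{\text{vertices within distance $r$ of a $G_i$ other than their own}\},\tag{2.2}$$

where only vertices of $G$ are counted.

The next lemma is standard [3, 9, 15]. We include the proof because our interaction is more general.

**Lemma 2.1.** *The limit $f=\lim(2n)^{-1}\log p_{2n}$ exists and is finite, and $p_n\le Ce^{fn}$. Moreover, $\liminf n^{-1}\log Z_n\ge f$.*

*Proof.* Take polygons with $n$ and $m$ edges. The first has an edge in its rightmost hyperplane perpendicular to $e_1$, and the second has an edge in its leftmost one. Apply to the second polygon a symmetry fixing $e_1$, and a translation, so that these edges differ by $(r+1)e_1$. Delete both edges and join their endpoints by two straight segments.

The new polygon has $n+m+2r$ edges. Given $n$, it determines the original pair up to boundedly many choices. By (2.1) and (2.2), $p_np_m\le Cp_{n+m+2r}$. Thus $p_{n-2r}/C$ is supermultiplicative. It grows at most exponentially, so Fekete's lemma gives the first two claims. The third follows by deleting one edge, or two consecutive edges, from a polygon. □

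Define the *weight* of a system by

$$W(G)=\exp(\Phi(G)-f|G|).$$

The weight of a family of systems is the sum of the weights of its members. Changing $j$ edges changes $W$ by a factor of at most $e^{Cj}$. By Lemma 2.1, the polygons of any given length, counted up to translation, have total weight at most $C$.

We use the theorems of Hall and Menger in the following forms [2].

**Lemma 2.2.** (a) *Suppose that the edges of a finite bipartite graph carry nonnegative numbers, which sum to $1$ at each vertex of a set $X$ on one side and to at most $1$ at each vertex on the other side. Then some matching covers $X$.*

(b) *If two vertex sets in a finite graph cannot be separated by deleting fewer than $j$ vertices, then they are joined by $j$ disjoint paths.*

The last lemma is the topological ingredient of [12, 14]. One takes for $P$ an arc tied in a trefoil, so that a small neighborhood of the solid cube meets the polygon in that knotted arc alone.

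**Lemma 2.3.** *For $d=3$ there is a pattern such that any polygon containing it in $j$ disjoint cubes has at least $j$ trefoil summands.*

## 3. Proof of the main result.

**3.1. The joining property.** We will enlarge a finite graph $H$ of maximum degree two, one edge at a time. Call the two ends of a path component *partners*. An end $u$ may *step* to a neighbor $v$, by adding the edge $uv$, if $v$ has degree zero or is an end other than the partner of $u$. A step creates neither a cycle nor a vertex of degree three.

We keep track of two disjoint sets of vertices, the *ports* and the *fresh* vertices. Every end of $H$ is a port, and every fresh vertex has degree zero. A port need not be an end. We allow ourselves to make steps between ports, to declare a fresh vertex a port, and to discard a port that is not an end. A vertex that has been a port is never fresh again.

To *advance* a port to a fresh neighbor is to declare that neighbor a port, step there if the old port is an end, and discard the old port. The new port then has degree at most one. An end adjacent to two ports of degree at most one can always step to one of them, since it has only one partner.

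We say that one set of ports *reduces* to another if these operations lead from the first to the second, whatever $H$ may be.

Write $\mathbb N=\{0,1,\dots\}$. Fix a prime $p>d$ and put $A_0=(d^3+d)p$. For $1\le t\le d$, let $\Delta_A=\{a\in\mathbb N^t:|a|=A\}$.

**Lemma 3.1.** *If $A>A_0$ and $\Delta_{A-1}$ is fresh, then the ports $\Delta_A$ reduce to $\Delta_{A-1}$, using no other vertices.*

*Proof.* Let $E$ consist of the $v\in\Delta_A$ that have at least two positive coordinates and satisfy $\sum_j jv_j\equiv0\pmod p$. Each vertex of $E$ has at least two neighbors in $\Delta_{A-1}$. No two vertices of $E$ share such a neighbor, since $u+e_i$ and $u+e_j$ give different residues when $i\ne j$.

It suffices to match $\Delta_A\setminus E$ into $\Delta_{A-1}$. Indeed, we can then advance the matched ports, declare the rest of $\Delta_{A-1}$ to be ports, and let each end in $E$ step to one of its neighbors there.

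To find the matching, put $D(v)=\sum_j(v_j-p)_+$, and for $v\in\Delta_A$ set

$$\theta(v,v-e_i)=\frac{(v_i-p)_+}{D(v)}.$$

These numbers sum to 1 at each $v$. At a vertex $u\in\Delta_{A-1}$ with exactly $\tau$ coordinates of size at least $p$, they sum to

$$\frac{D(u)+\tau}{D(u)+1}=1+\varepsilon_u,\qquad \varepsilon_u=\frac{\tau-1}{D(u)+1}\le\frac{t}{A-tp}\le\frac1{t^2p}.$$

We pass each positive excess $\varepsilon_u$ to a vertex of $E$. Suppose that $\tau\ge2$. Let $u_i$ be a largest coordinate of $u$, and choose $j\ne i$ with $u_j\ge p$. Define

$$u^\ell=u+\ell(e_i-e_j),\qquad v^\ell=u^\ell+e_i=u^{\ell+1}+e_j.$$

The vertices $v^0,\dots,v^{p-1}$ have two positive coordinates and give all residues modulo $p$. So one of them, say $v^{\ell_*}$, is in $E$. Subtract $\varepsilon_u$ from $\theta(v^\ell,u^\ell)$ for $\ell\le\ell_*$, and add it to $\theta(v^\ell,u^{\ell+1})$ for $\ell<\ell_*$. This lowers the sums at $u$ and at $v^{\ell_*}$ by $\varepsilon_u$ and changes no other sum.

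Do this for every such $u$. Each number that we decrease was initially at least $1/t$, because the $i$th coordinate of $v^\ell$ is its largest. It is decreased at most $tp$ times, at most once for each choice of $j$ and $\ell$. It therefore stays nonnegative, and Lemma 2.2(a) gives the matching. □

**Lemma 3.2.** *Let $U\subset\mathbb Z^{d-1}$ be finite and connected, let $w,w'\in U$ be adjacent, and let $L\ge2|U|$. If $U\times\{1,\dots,L\}$ is fresh, then the ports $U\times\{0\}$ reduce to $\{w,w'\}\times\{L\}$, using only this fresh set.*

*Proof.* Take a spanning tree of $U$ containing the edge $ww'$. If it has at least three vertices, it has a leaf $v\notin\{w,w'\}$. Let $u$ be the neighbor of $v$, and let $u'\ne v$ be another neighbor of $u$ in the tree.

Advance all ports by one layer. If the ports over $v$ and $u$ are now partners, step the end over $u$ to the port over $u'$. Advance all ports again. The ports over $v$ and $u$ are now not partners, so an end over $v$, if there is one, can step to the port over $u$. Discard the port over $v$.

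We have removed a leaf using two layers. Repeat until only $w$ and $w'$ remain, and advance them to layer $L$. □

**Lemma 3.3.** *For every $M$ there is a $k>r$ with the following property. If the ports are $\{|x|=k\}$ and the fresh vertices are $\{|x|<k\}$, then the ports reduce to two. These two have distinct neighbors on the boundary of a fixed box of vertices that are still fresh, and all sides of this box are at least $M$.*

*Proof.* Put $N=2\cdot3^d$. Choose even integers $m_d,m_{d-1},\dots,m_1$ in this order, each sufficiently large in terms of $d$, $M$ and those already chosen. Take $k>dm_1+A_0+r$.

For a vector $x$, let $x^*_1\ge x^*_2\ge\cdots$ be the absolute values of its coordinates in decreasing order. Define

$$K=\{x\in\mathbb Z^d:x^*_s<m_s\text{ for all }s\},\qquad Y_t=\{y\in\mathbb Z^{d-t}:y^*_s<m_{t+s}\text{ for all }s\}.$$

The set $K$ is fresh. Each $Y_t$ is connected and contains the origin.

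*Zones.* If $x\notin K$, let $t$ be the largest index with $x_t^*\ge m_t$. Exactly $t$ coordinates of $x$ then have absolute value at least $m_t$. It follows that the complement of $K$ is the disjoint union of the *zones*

$$\{x:\ \sigma_jx_j\ge m_t\text{ for }j\in J,\ \ (x_j)_{j\notin J}\in Y_t\}.$$

Here $J$ is a nonempty subset of $\{1,\dots,d\}$, $\sigma\in\{\pm1\}^J$, and $t=|J|$ is the *type* of the zone. There are $3^d-1$ zones.

Fixing $y=(x_j)_{j\notin J}$ gives a *slice* of the zone. It is a copy of $\mathbb N^t$, with coordinates $a_j=\sigma_jx_j-m_t$. The ports in it form $\Delta_A$, where $A=k-tm_t-|y|>A_0$. Applying Lemma 3.1 repeatedly, we reduce them to $\Delta_{A_0}$ in every slice.

*Tubes.* Fix a zone and let $i=\min J$. Its remaining ports lie on distinct lines parallel to $e_i$. Advance each along its line, through the unused part of its slice, until $\sigma_ix_i=m_t-1$. The ports now form a copy of the connected set

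$$U_t=\{a\in\mathbb N^{t-1}:|a|\le A_0\}\times Y_t.$$

This set has at least two elements, and its size is bounded in terms of $d$ and $m_{t+1},\dots,m_d$. The *tube* of the zone is the part of the cylinder over these ports on which $m_t/2\le\sigma_ix_i<m_t$.

A point of the tube has exactly $t$ coordinates of absolute value at least $m_t/2$, namely those in $J$, with signs $\sigma$. They are at most $m_t+A_0$ in absolute value, and one of them is less than $m_t$. The other coordinates form a point of $Y_t$. Hence the tubes lie in $K$ and are pairwise disjoint.

By Lemma 3.2, the ports in the tube reduce to two adjacent ports in its last layer. We take one of them to be the point $q$ with $\sigma_iq_i=m_t/2$, with $\sigma_jq_j=m_t$ for $j\in J\setminus\{i\}$, and with all other coordinates zero. In all, $N_0=2(3^d-1)<N$ ports remain.

*Corridors.* For each zone, follow the lattice path from $q-(N+1)\sigma_ie_i$ to the origin that first brings coordinate $i$ to zero, and then brings the other coordinates in $J$ to zero one at a time. The *corridor* of the zone is the union of the cubes $x+[-N,N]^d$ over the vertices $x$ of this path.

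A point of a corridor of type $t$ has at most $t$ coordinates exceeding $N$ in absolute value. At most $t-1$ of them reach $m_t/2$, and none exceeds $m_t+N$. These three facts show, respectively, that the corridor misses the tubes of type greater than, equal to, and less than $t$. They also show that it lies in $K$. Thus all corridors are fresh.

The corridor with $J=\{2\}$ and $\sigma_2=1$ contains the row

$$T=\{x:\ x_1=N,\ \ 2N<x_2\le3N,\ \ x_j=0\text{ for }j>2\}.$$

We claim that the $N_0$ ports can be joined to $T$ by disjoint paths through the corridors. Let $X$ be any set of fewer than $N_0$ vertices. Call a vertex *clear* if, for some $j$, its $j$th coordinate differs from the $j$th coordinate of every vertex of $X$.

In each of our cubes, the clear vertices form a union of full coordinate cross-sections, with at least one in every direction. They therefore form a connected set. Consecutive cubes share a clear vertex, and every corridor contains the cube at the origin. So the clear vertices of all the corridors form a connected set that avoids $X$. This set meets $T$, since $T$ has $N$ different second coordinates.

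From each port, draw the straight segment that continues $N$ steps into its corridor. These $N_0$ segments are disjoint, so one of them avoids $X$. That segment contains a clear vertex of its corridor. Thus $X$ does not separate the ports from $T$, and Lemma 2.2(b) proves the claim. Stop each path at its first visit to $T$, advance the ports along the paths, and declare the rest of $T$ to be ports.

Finally, consider the box

$$R=\{x:\ x_1>N,\ \ x_2>N,\ \ x_1^*<m_d/2\}\subset K.$$

It misses the tubes. It also misses the corridors, because a corridor point with two coordinates exceeding $N$ in absolute value has one of absolute value at least $m_d-N$. So $R$ is fresh. Apply Lemma 3.2 to $T$, in the direction $e_1$, with $L=2N$. This leaves two ports next to the fresh box $\{x\in R:x_1>3N\}$, whose sides are at least $M$ if $m_d$ is large. □

We can now prove the joining property in the form that we need. The *interior* of the ball $B=\{|x|\le k\}$ is $\{|x|<k\}$.

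**Lemma 3.4.** *For each pattern $(P,Q)$ there are $k>r$ and $z\in\mathbb Z^d$, with $z+Q$ in the interior of $B$, such that the following can be achieved by changing only edges contained in $B$.*

(a) *In a system consisting of polygons, those that meet the interior of $B$ can be replaced by at most one polygon, with the others left unchanged.*

(b) *A polygon that meets both the interior and the complement of $B$ can be replaced by a polygon in which the pattern occurs at $z$. Likewise, a path that meets the interior and has both ends outside $B$ can be replaced by a path with the same ends in which the pattern occurs at $z$.*

*Proof.* Take $k$ from Lemma 3.3, with $M$ large in terms of $Q$. Let $R'$ be the final fresh box, and place $z+Q$ inside it at distance at least 3 from its complement. In the case of a path, join its ends by an auxiliary edge, to be removed afterward.

Let $H$ be obtained by deleting all edges contained in $B$. Each such edge has an endpoint in the interior, so polygons that avoid the interior are untouched. The other polygons break into paths with ends on $\{|x|=k\}$, or disappear. If no path is left, we are in case (a) and there is nothing more to do.

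Otherwise, apply Lemma 3.3. Steps only add edges and never create a cycle, and at most two ends remain. So all the paths have become a single path, whose ends are the last two ports.

The graph $R'\setminus(z+Q)$ is 2-connected. The two ports have distinct neighbors in it, and so do the two ends of $z+P$. By Lemma 2.2(b), we can join the ports to the ends of $z+P$ by two disjoint paths through this graph. Adding these paths and $z+P$ closes a single polygon in which the pattern occurs at $z$. □

By translation, the lemma applies to a ball with any center.

**3.2. Walks and polygons.** We first show that keeping a small number of polygons separate gains little entropy. In this subsection Lemma 3.4 is used with an arbitrary fixed pattern.

**Lemma 3.5.** *Let $n\ge2$ and $1\le j\le n$. The systems in $[-n,n]^d$ that consist of at most $j$ polygons have total weight at most $n^{Cj}$.*

*Proof.* Suppose that two polygons of the system are within distance $r$ of each other. Center a ball at a vertex of one that is within distance $r$ of the other. Both meet its interior, so Lemma 3.4(a) reduces the number of polygons. Repeat until no two polygons are within distance $r$.

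This takes at most $j$ operations, and the system stays in $[-Cn,Cn]^d$. Each operation changes the weight by a bounded factor. It can be undone if we know the center of the ball and the old edges in it, for which there are at most $Cn^d$ possibilities.

By (2.2), the weight of the final system is the product of the weights of its polygons. A polygon in $[-Cn,Cn]^d$ has at most $Cn^d$ possible lengths, and each translation class has at most $Cn^d$ possible positions. By Lemma 2.1, the total weight of single polygons in this box is at most $Cn^{2d}$. Summing over the number of operations and the number of final polygons gives the bound. □

*Proof of Theorem 1.1.* By Lemma 2.1, it suffices to show that $Z_ne^{-fn}\le n^{C\sqrt n}$. Put $\ell=\lceil\sqrt n\rceil$, and let $\omega$ be an $n$-step walk with ends $u$ and $u'$.

Each vertex is within distance $r$ of boundedly many hyperplanes $\{x_1=h+\frac12\}$, $h\in\mathbb Z$. We can therefore choose $h\in[u_1,u_1+\ell)$ so that at most $C\sqrt n$ vertices of $\omega$ are within distance $r$ of this hyperplane. Choose $\{x_2=h'+\frac12\}$ in the same way, with $h'\in[u_2',u_2'+\ell)$. Call these two hyperplanes the *mirrors*.

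We next bring the ends to the mirrors. Given an end $u$ of a system, put $v=u+e_1$. If the edge $uv$ is present, delete it. Otherwise add it, and if $v$ now has degree three, delete one of its two old edges. The result is a system with at most one more polygon than before. Either the end has moved to a vertex whose first coordinate is larger by 1 or 2, or it has cancelled with the other end.

After at most $\ell$ such moves, the first end has first coordinate $h$ or $h+1$. Move the second end in the direction $e_2$ in the same way, until its second coordinate is $h'$ or $h'+1$. If the ends cancel at any time, stop.

Now delete all edges that cross a mirror. This leaves four systems $G_1,\dots,G_4$, one in each of the regions cut out by the mirrors. Their union differs from $\omega$ in at most $C\sqrt n$ edges. For a suitable constant $D$, each $G_i$ satisfies the following conditions:

- it lies in its region and in $[-Dn,Dn]^d$;
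- at most $D\sqrt n$ of its components are polygons;
- at most $D\sqrt n$ of its vertices are within distance $r$ of a mirror;
- each of its ends is at distance $\frac12$ from a mirror.

By (2.1) and (2.2), $W(\omega)\le e^{C\sqrt n}\prod_iW(G_i)$. There are at most $n^{C\sqrt n}$ choices for the mirrors and for the edges that were changed. It thus suffices to show that, for fixed mirrors and a fixed region, the systems satisfying the four conditions have total weight at most $n^{C\sqrt n}$. There are at most $n^{C\sqrt n}$ possible sets of ends, so we may also fix the set $T$ of ends. Let $S$ be the total weight of the systems that remain.

Take any four of these systems. Leave the first in place, and reflect the others into the other three regions. Join each end by an edge to its image across the first mirror if it is next to that mirror, and across the second mirror otherwise. Since the four systems have the same ends before reflection, every end receives exactly one new edge.

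The result lies in $[-Cn,Cn]^d$ and consists of at most $4D\sqrt n+2|T|\le C\sqrt n$ polygons. It determines the four systems. By (2.1), (2.2) and the reflection invariance of $\Phi$, its weight is at least $e^{-C\sqrt n}$ times the product of theirs. Lemma 3.5 now gives $S^4\le n^{C\sqrt n}$, as required. □

**3.3. Patterns.** It remains to show that a walk cannot afford to miss linearly many opportunities to contain a pattern.

*Proof of Theorem 1.2.* Take $k$ and $z$ from Lemma 3.4. For large $n$, we can choose greedily $M=\lfloor cn\rfloor$ vertices on any $n$-step walk, at distance more than $2k$ from each other and more than $k$ from the ends. Fix such a choice for each walk. The balls of radius $k$ around the chosen vertices are disjoint.

Let $j=\lfloor\delta n\rfloor$, where $\delta>0$ will be chosen small. The constants below do not depend on $\delta$. Let $\mathcal B$ be the set of $n$-step walks in which the pattern occurs fewer than $j$ times.

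Given $\omega\in\mathcal B$ and a set $I$ of $j$ of its chosen vertices, apply Lemma 3.4(b) in turn to the balls centered at the points of $I$. Each application leaves the edges in the other balls untouched, so the hypotheses continue to hold. We obtain a walk $\omega_I$ from the origin with the following properties:

- it differs from $\omega$ in at most $Cj$ edges, so $W(\omega)\le e^{Cj}W(\omega_I)$;
- the pattern occurs in it at $x+z$ for every $x\in I$;
- the pattern occurs in it at most $Cj$ times in all.

The last property holds because a change inside one ball creates boundedly many occurrences.

Given $\omega_I$, there are therefore at most $2^{Cj}$ possibilities for $I$. Given $I$ as well, there are at most $C^j$ possibilities for the old edges in the balls, and these determine $\omega$. Summing over the pairs $(\omega,I)$ and using Theorem 1.1, we get

$$\binom MjW(\mathcal B)\le C^j\sum_{m\le Cn}Z_me^{-fm}\le C^je^{o(n)}.$$

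We have $\binom Mj\ge(M/j)^j$. Choose $\delta$ so small that $M/j\ge e^2C$ for all large $n$. Then $W(\mathcal B)\le e^{-2j+o(n)}$. By Theorem 1.1, the total weight of all $n$-step walks is $e^{o(n)}$. This proves the claim for walks, with $\varepsilon=\delta/2$.

For polygons, run the same argument on translation classes, with $p_m$ in place of $Z_m$. At each application of Lemma 3.4(b), the polygon meets the complement of the ball because it still passes through the interiors of the other balls. □

*Proof of Corollary 1.3.* Apply Theorem 1.2 to the pattern of Lemma 2.3. A translate of $Q$ meets boundedly many other translates. So among $\varepsilon n$ occurrences, at least $cn$ lie in pairwise disjoint cubes. □
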